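\documentclass[reqno,a4paper,10pt]{amsart}
\usepackage{amsfonts,amssymb,amsmath}
\usepackage{enumerate}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{maintheorem}{Theorem}
\newtheorem{restatement}{Theorem}

\def\SO{{\rm SO}}
\def\Sp{{\rm Sp}}
\def\GL{{\rm GL}}
\def\A{\mathbb{A}}
\def\Q{\mathbb{Q}}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\C{\mathbb{C}}

\begin{document}
\title[Fourier coefficients on $\SO(4,n)$]{On the growth of Fourier coefficients of quaternionic cusp forms for $\SO(4,n)$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
I determine the exponent of growth of the Fourier coefficients of quaternionic cusp forms on $\SO(4,n)$ for even $n\geq 56$. In weight $\ell$ and any level the coefficient of index $w$ is $O(\|w\|^{2\ell-2+\epsilon})$, whereas Hecke's bound has exponent $2\ell+2$. Theta lifts from $\Sp(4)$ attain the new exponent. The upper bound also holds for odd $n$. It is a case of an estimate for all square-integrable automorphic functions on orthogonal groups of large dimension, which is proved by induction on scales using the unramified unitary dual.
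\end{abstract}
\maketitle

\section{Introduction}

A cusp form is a bounded function on the group, and this gives Hecke's bound for its Fourier coefficients. For elliptic modular forms the true exponent was found by Deligne. On larger groups the Fourier coefficients along a maximal parabolic subgroup usually do not come from a unique local model. They are then not determined by Hecke eigenvalues, and even the Ramanujan conjecture does not say how large they are. For Siegel modular forms the problem goes back to Resnikoff and Salda\~na~\cite{RS}. The estimates of B\"ocherer and Kohnen~\cite{BK}, and the recent improvement~\cite{deg2} in degree two, are still some distance from the expected exponents.

Quaternionic modular forms are a second class of automorphic forms with numerical Fourier coefficients. The coefficients were introduced for $G_2$ by Gan, Gross, and Savin~\cite{GGS}, who also proved Hecke's bound for them. Pollack~\cite{P1} made the expansion explicit for the other quaternionic groups, building on work of Wallach~\cite{W2}. For $\SO(4,n)$ the coefficients $c_\phi(w)$ are indexed by pairs $w$ of vectors in a lattice of signature $(2,n-2)$; see \cite{P2,JMNPR}. In weight $\ell$ Hecke's bound is $c_\phi(w)\ll\|w\|^{2\ell+2}$, and I know of no better general exponent in the literature.

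In this paper I show that for $n\geq56$ the exponent can be lowered to $2\ell-2+\epsilon$, and that for even $n$ it cannot be lowered further. The proof of the upper bound does not use the quaternionic condition. It applies to every square-integrable function, and to the stabilizer of an isotropic subspace of any dimension $r\geq2$, provided that the quadratic space is large enough.

Several ingredients are borrowed. Venkatesh~\cite{V} bounds a twisted horospherical integral by first averaging over a short piece of the unipotent group, then taking absolute values, and finally applying equidistribution. I use a nonarchimedean version of this device. The passage from horospheres to matrix coefficients is the thickening argument of Margulis~\cite{KM}. The notion of rank, and its independence of the place, are due to Howe~\cite{H} and Li~\cite{L1,L4}. The unramified unitary dual was classified by Barbasch and Moy~\cite{BM} and by Mui\'c and Tadi\'c~\cite{MT}.

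Used directly, Venkatesh's argument gives only a fraction of the spectral gap. The estimate needed here is stronger than the full spectral gap, and two further steps are required to reach it. First, the representations responsible for the gap are almost orthogonal to a Fourier coefficient of full rank, so they may be discarded even after absolute values have been taken. Second, the remaining slow rates of decay form a finite set. The horospherical integrals therefore satisfy an approximate linear recurrence, which bounds them at one scale by their values at a much smaller scale. Iterating this loses nothing in the exponent.

\section{Summary of Results}

Let $V$ be a nondegenerate quadratic space over $\Q$, and let $G=\SO(V)$. The Fourier coefficients in the next theorem are defined in Section~\ref{qmf}, and $\|\cdot\|$ is any fixed norm.

\begin{maintheorem}\label{thm1}
Suppose that $V$ has signature $(4,n)$ with $n\geq56$. Let $\phi$ be a cuspidal quaternionic modular form on $G$ of weight $\ell$ and arbitrary level. Then for every $\epsilon>0$
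\begin{equation*}
 c_\phi(w)\ll_{\phi,\epsilon}\|w\|^{2\ell-2+\epsilon}.
\end{equation*}
If $n$ is even, and $\ell$ is even and sufficiently large, then there is such a form with $|c_\phi(w)|\gg\|w\|^{2\ell-2}$ for infinitely many $w$.
\end{maintheorem}

Let $S(w)$ be the Gram matrix of $w$. On any cone where $\|w\|^4\ll\det S(w)$, the theorem replaces Hecke's $\det S(w)^{(\ell+1)/2}$ by $\det S(w)^{(\ell-1)/2+\epsilon}$. I do not prove this form of the bound outside such cones. The condition $n\geq 56$ comes from the method, which does not reach $\SO(4,4)$.

Now let $V$ have any signature. Let $P=MN$ be the stabilizer of an isotropic subspace of dimension $r$, so that $M\cong\GL_r\times\SO(V_0)$. Write $a(t)$ for the scalar $t$ in $\GL_r$. The Fourier coefficients $f_w$ along $N$ are indexed by $w=(w_1,\ldots,w_r)\in V_0^r$. Put
\begin{equation*}
 m=\dim V,\qquad \sigma=\tfrac12\left(\lfloor m/2\rfloor-3r+1\right).
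\end{equation*}

\begin{maintheorem}\label{thm2}
Suppose that $r\geq2$, that $m\geq6r(2r+1)$, and that $V$ has a rational isotropic subspace of dimension $2r$. Let $K\subset G(\A_{\rm fin})$ be an open compact subgroup, and let $\Omega\subset G(\R)$ be compact. For every right $K$-invariant $f\in L^2(G(\Q)\backslash G(\A))$, every linearly independent $w\in V_0^r$, and every $T\geq1$,
\begin{equation*}
 \int\limits_\Omega\left|f_w\left(a_\infty(T^{-1})b\right)\right|db\ \ll\ T^{-r^2+\epsilon}\,\big(\log(2+\|w\|)\big)^{\sigma}\,\|f\|_2 .
\end{equation*}
The implied constant is independent of $f$, $w$, and $T$.
\end{maintheorem}

Sections~\ref{unram} and~\ref{singular} contain the representation theory. Section~\ref{global} majorizes $f_w$ by an integral $B(j,k)$ and expresses that integral as a matrix coefficient. The small representations are removed in Section~\ref{share}, and the induction is carried out in Section~\ref{induction}. Section~\ref{theta} gives the lower bound for theta lifts.

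\section{Notation}

Let $\A$ be the ring of adeles of $\Q$, and let $\psi$ be the standard character of $\Q\backslash\A$. For an algebraic group $H$ write $[H]=H(\Q)\backslash H(\A)$. Right translation is denoted by $R$. Compact groups, and the quotients $[H]$ with $H$ unipotent, have measure one.

Let $(\ ,\ )$ be the bilinear form on $V$. Identify the Lie algebra of $G$ with $\wedge^2V$ by $(x\wedge y)v=(y,v)x-(x,v)y$. An isotropic subspace $Y$ gives an abelian unipotent subgroup
\begin{equation*}
 Z_Y=\exp(\wedge^2Y),
\end{equation*}
whose characters are identified, by means of $\psi$, with alternating forms on $Y$.

The hypotheses of Theorem~\ref{thm2} are in force from now on. They imply
\begin{equation}\label{sigma}
 3r^2<\sigma\leq\frac m4-r-\frac12 .
\end{equation}

\section{Fourier Coefficients}\label{qmf}

\subsection{The Parabolic Subgroup}
Write $V=X\oplus V_0\oplus X^*$, where $X$ and $X^*$ are isotropic with dual bases $e_1,\ldots,e_r$ and $e_1^*,\ldots,e_r^*$, and $V_0$ is their orthogonal complement. Then $P$ is the stabilizer of $X$. Let $\bar N$ be the opposite unipotent radical. The elements of $N$ are
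\begin{equation*}
 u(x,z)=\exp\Big(\sum_i e_i\wedge x_i+z\Big),\qquad x\in V_0^r,\quad z\in\wedge^2X,
\end{equation*}
and $a(t)u(x,z)a(t)^{-1}=u(tx,t^2z)$. Write $a_v(t)$ for $a(t)$ placed at $v$. Define
\begin{equation*}
 \psi_w(u(x,z))=\psi\Big(\sum_i(w_i,x_i)\Big),\qquad f_w(g)=\int\limits_{[N]}f(ug)\,\overline{\psi_w(u)}\,du .
\end{equation*}
The group $M$ acts on $V_0^r$ by $\psi_{hw}(u)=\psi_w(h^{-1}uh)$.

Fix a lattice $L_0\subset V_0$, and let $L$ be generated by $L_0$ and the $e_i,e_i^*$. After shrinking $K$, assume that $K=\prod_vK_v$. Choose a finite set of primes $S$, containing $2$, such that $L_v$ is self-dual and $K_v=\SO(L_v)$ for $v\notin S$. Call a prime \emph{good} if it is not in $S$ and $G$ splits there. The good primes have positive density.

Fix a good prime $p$, and put $a_p=a_p(p)$. Choose $j_0\geq1$ such that $a_v(p^{j_0})\in K_v$ for all primes $v\neq p$. Left invariance under the rational element $a(p^j)$ gives
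\begin{equation}\label{switch}
 f_w\left(a_\infty(p^{-j})b\right)=f_{p^{-j}w}\left(b\,a_p^j\right),\qquad b\in G(\R),\quad j_0\mid j .
\end{equation}
In Sections~\ref{unram} through~\ref{induction}, implied constants and constants $C$ depend only on the fixed data $V$, $P$, $L$, $K$, $\Omega$, and $p$, and on $\epsilon$ where it occurs.

\subsection{Quaternionic Modular Forms}
Suppose that $V$ has signature $(4,n)$ and that $r=2$. A quaternionic modular form of weight $\ell$ is an automorphic form $\phi$ with values in ${\rm Sym}^{2\ell}\C^2$. It transforms under $\SO(4)\times\SO(n)$ through one of the two simple factors of $\SO(4)$, and it is annihilated by the Schmid operator. See \cite[\S4]{JMNPR} for details. I use only the following part of the theory.

\begin{theorem}[Pollack \cite{P1}; see also \cite{JMNPR}]\label{whittaker}
Let $\phi$ be cuspidal, and let $f$ be its suitably normalized coordinate of weight zero. There is a real linear map $\beta:V_0(\R)^2\rightarrow\C$ such that for $t>0$
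\begin{equation*}
 f_w(a_\infty(t))=c_\phi(w)\,t^{2\ell+2}K_0\left(t|\beta(w)|\right).
\end{equation*}
Here $K_0$ is the Bessel function. The number $c_\phi(w)$, and with it the right hand side, is zero unless $S(w)$ is positive definite and $\beta(w)\neq0$.
\end{theorem}

The numbers $c_\phi(w)$ are the Fourier coefficients of $\phi$.

\section{Unramified Unitary Representations}\label{unram}

Let $\pi$ be an irreducible unramified unitary representation of $G(\Q_p)$. Regard its Satake parameter as the multiset of its $2\lfloor m/2\rfloor$ eigenvalues in the standard representation of the dual group. A \emph{string} of length $l$ is a multiset
\begin{equation*}
 \left\{\zeta p^{\alpha+(l-1)/2},\ \zeta p^{\alpha+(l-3)/2},\ \ldots,\ \zeta p^{\alpha-(l-1)/2}\right\},\qquad|\zeta|=1,\quad\alpha\in\R .
\end{equation*}
The following is a weak form of the classification.

\begin{theorem}[Barbasch--Moy \cite{BM}, Mui\'c--Tadi\'c \cite{MT}]\label{dual}
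The Satake parameter of $\pi$ is a union of
\begin{enumerate}[1.]
\item pairs of mutually inverse strings with $|\alpha|<1$, and
\item single strings with $\alpha=0$, $\zeta=\pm1$, and $l\equiv m-1\pmod2$.
\end{enumerate}
\end{theorem}

For even $m$, the paper \cite{MT} treats the full orthogonal group. The statement for $\pi$ follows by applying it to the unramified constituent of the induced representation.

\begin{defn}
Let $P'$ be the parabolic subgroup of $G(\Q_p)$ with Levi factor $\GL_1^{r-1}\times\SO_{m-2r+2}$. The representation $\pi$ is small if it is a subquotient of a representation induced from an unramified character of $P'$.
\end{defn}

The character is allowed to restrict on $\SO_{m-2r+2}$ to the unramified quadratic character of the spinor norm.

Let $J=N(\Z_p)M(\Z_p)\bar N(p\Z_p)$ be the parahoric subgroup attached to $P$, and let $e_J$ denote averaging over $J$. In any unitary representation the operator $U=e_J\,a_p\,e_J$ has norm at most one. The Iwahori factorization gives $U^i=e_J\,a_p^i\,e_J$ for $i\geq1$.

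\begin{lem}\label{eigen}
If $\pi$ is not small, then every eigenvalue of $U$ on $\pi^J$ either has absolute value at most $p^{-\sigma}$, or equals $\pm p^{-e}$ for an integer $e\geq r^2$.
\end{lem}
\begin{proof}
The nonzero eigenvalues of $U$ are eigenvalues of $a_p$ on the unnormalized Jacquet module $\pi_N$ \cite[\S4.1]{C}. Since $\pi$ is a subquotient of an unramified principal series, each of them has the form
\begin{equation}\label{exponent}
 \delta_P^{1/2}(a_p)\,s_1\cdots s_r=\prod_{i=1}^rp^{-(m/2-i)}s_i ,
\end{equation}
where $s_1,\ldots,s_r$ occupy distinct positions in the Satake parameter.

Call a string in Theorem~\ref{dual} \emph{long} if $l>m/2$. There is at most one long string, and it is of the second kind. Its length is $m-1-2j$ for some integer $j\geq0$, and its entries are $\zeta p^{m/2-j-i}$ for $i=1,2,\ldots,l$. All entries of the other strings have absolute value at most $p^{m/4+1/2}$. In particular, for $i\leq r$ the $i$th largest entry of the parameter has absolute value at most $p^{m/2-i}$.

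If some $s_i$ is not on a long string, it follows that \eqref{exponent} has absolute value at most $p^{-(m/2-r)+m/4+1/2}$. This is at most $p^{-\sigma}$ by \eqref{sigma}.

If all the $s_i$ are on a long string, then \eqref{exponent} equals $\pm p^{-e}$ with an integer $e\geq rj$. It remains to see that $j\geq r$. Otherwise the parameter contains the string with $\alpha=0$, sign $\zeta$, and length $m-2r+1$. When $m$ is even it contains a further entry $\zeta$, because $\zeta$ has even multiplicity. These entries form the Satake parameter of an unramified character of $\SO_{m-2r+2}$, and the other entries form $r-1$ inverse pairs. Hence $\pi$ would be small.
\end{proof}

Let $D$ be the order of the absolute Weyl group of $G$, so that $\dim\pi^J\leq D$. Define
\begin{equation*}
 Q(z)=\prod_{e\in\Z,\ r^2\leq e<\sigma}\left(z^2-p^{-2e}\right)^D,\qquad d=\deg Q .
\end{equation*}

\begin{prop}\label{polynomial}
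For all $\pi$ which are not small and all $i\geq0$, the norm of $U^iQ(U)$ on $\pi^J$ is $O\left((i+1)^Dp^{-\sigma i}\right)$.
\end{prop}
\begin{proof}
The operator $Q(U)$ has bounded norm. By Lemma~\ref{eigen} its image is a $U$-stable subspace on which all eigenvalues have absolute value at most $p^{-\sigma}$. In a suitable orthonormal basis of this subspace, $U$ is the sum of a diagonal matrix of norm at most $p^{-\sigma}$ and a strictly upper triangular matrix of norm at most $2$. Expand the $i$th power of this sum. A term with $D$ or more strictly upper triangular factors is zero, and the other terms give the stated bound.
\end{proof}

\section{Singular Automorphic Functions}\label{singular}

Decompose $L^2([G])$ as a direct integral under $G(\Q_p)$. The small representations form a closed subset of the unramified unitary dual. Let $\mathcal P$ be the corresponding spectral projection, and let $\mathcal H$ be its image. The projection $\mathcal P$ commutes with all of $G(\A)$.

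The next proposition is a case of the principle of Howe and Li that rank does not depend on the place \cite{H,L4}. I include the argument.

\begin{prop}\label{rank}
Let $\varpi$ be a prime, and let $X'\subset V(\Q_\varpi)$ be an isotropic subspace. The spectral measure of $Z_{X'}(\Q_\varpi)$ on $\mathcal H$ is supported on the alternating forms of rank less than $2r$.
\end{prop}
\begin{proof}
Let $Y\subset V$ be a rational isotropic subspace of dimension $2r$. For a prime $v$, let $\mathcal S_v$ be the space of $\eta\in C_c^\infty(Z_Y(\Q_v))$ whose Fourier transform $\hat\eta$ vanishes on the degenerate forms.

First I show that $\mathcal S_p$ annihilates $\mathcal H$. Let $F$ belong to a representation induced from a character of $P'$, and let $g\in G(\Q_p)$. The group $g^{-1}P'g$ is the stabilizer of a flag in an isotropic subspace $X_g$ of dimension $r-1$. Put $Y'=Y(\Q_p)\cap X_g^\perp$, so that $\dim Y'>r$. The group $Z_{Y'}$ fixes $X_g$ pointwise and is divisible. Therefore, the function $z\mapsto F(gz)$ on $Z_Y(\Q_p)$ is invariant under $Z_{Y'}$. An alternating form on $Y$ that vanishes on $Y'$ is degenerate, so every $\eta\in\mathcal S_p$ has integral zero over each coset of $Z_{Y'}$. Thus $\eta$ annihilates $F$, hence every small representation, hence $\mathcal H$.

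Let $F\in\mathcal H$ be continuous; such functions are dense in $\mathcal H$. For a rational alternating form $\xi$, let $F^\xi$ be the Fourier coefficient of $F$ along $[Z_Y]$. If $g_v=1$, then
\begin{equation}\label{convolve}
 (R(\eta)F)^\xi(g)=\hat\eta(\xi)F^\xi(g),\qquad\eta\in\mathcal S_v .
\end{equation}
Take $v=p$ and $g=1$, and apply this to all translates of $F$. It follows that $F^\xi=0$ for every nondegenerate $\xi$.

Now take $v=\varpi$. The right hand side of \eqref{convolve} vanishes for every $\xi$, so $R(\eta)F$ vanishes at all $g$ with $g_\varpi=1$. Since $G(\Q)$ is dense in $G(\Q_\varpi)$, it vanishes identically. Hence $\mathcal S_\varpi$ annihilates $\mathcal H$.

All isotropic subspaces of dimension $2r$ are conjugate under $G(\Q_\varpi)$. So a form in the support of the spectral measure of $Z_{X'}$ is degenerate on every subspace of $X'$ of dimension $2r$. Its rank is less than $2r$.
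\end{proof}

\section{The Global Integral}\label{global}

In this section and the next two, $f$ is continuous and right $K$-invariant with $\|f\|_2=1$. Let $\varpi\neq p$ be a good prime. Suppose that $w\in V_0^r$ is integral at $\varpi$, and that its components are linearly independent modulo $\varpi$. All estimates will be uniform in $f$, $w$, and $\varpi$.

\subsection{A Majorant for the Fourier Coefficient}
Let $k\geq0$ and $q=\varpi^k$. Put $N_k=a_\varpi(q)^{-1}N(\Z_\varpi)a_\varpi(q)$, and define
\begin{align*}
 \Pi_kf&=\int\limits_{N_k}\overline{\psi_w(u)}\,R(u)f\,du,\\
 B(j,k)&=\int\limits_\Omega\int\limits_{[N]}\left|\Pi_kf\left(u\,b\,a_p^j\right)\right|du\,db .
\end{align*}

\begin{lem}\label{monotone}
For all $j,k\geq0$,
\begin{equation*}
 \int\limits_\Omega\left|f_w\left(b\,a_p^j\right)\right|db\leq B(j,k+1)\leq B(j,k).
\end{equation*}
\end{lem}
\begin{proof}
An element of $N(\Q_\varpi)$ commutes with $b\,a_p^j$, and can then be absorbed in the integral over $[N]$. Hence $f$ and $\Pi_{k+1}f$ have the same $w$-th coefficient at $b\,a_p^j$, which gives the first inequality. The second follows in the same way from $\Pi_{k+1}f=\Pi_{k+1}\Pi_kf$ and the triangle inequality.
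\end{proof}

Let $M_k$ be the stabilizer in $M(\Z_\varpi)$ of $w$ modulo $q$, and let $\nu_k$ be its index. Define
\begin{equation*}
 \Psi_k=R\left(a_\varpi(q^2)\right)|\Pi_kf| .
\end{equation*}

\begin{lem}\label{invariance}
The function $\Psi_k$ is right invariant under $M_k$, under $\bar N(\Z_\varpi)$, and under $K_v$ for $v\neq\varpi$. Furthermore, $\|\Psi_k\|_2\leq\nu_k^{-1/2}$.
\end{lem}
\begin{proof}
Invariance under $K_v$ is clear, and so is the case $k=0$. Let $k\geq1$. For $h\in M(\Z_\varpi)$, the vector $R(h)\Pi_kf$ is the projection of $f$ to the $\psi_{hw}$-eigenspace of $N_k$. Two such characters of $N_k$ agree exactly when their indices agree modulo $q$. So $\Pi_kf$ is invariant under $M_k$, and it is one of $\nu_k$ orthogonal components of $f$ of equal norm. This proves the norm bound.

Let $K(q)\subset K_\varpi$ be the principal congruence subgroup, and let $K'=a_\varpi(q)^{-1}K(q)a_\varpi(q)$. Then $K'=(K'\cap N)(K'\cap M\bar N)$. The second factor lies in $K_\varpi$. The first factor consists of the $u(x,z)$ with $x$ and $qz$ integral, so it lies in $N_k$ and $\psi_w$ is trivial on it. Therefore, $\Pi_kf$ is unchanged when $f$ is replaced by its average over $K'$. Since $N_k$ normalizes $K'$, it follows that $\Pi_kf$ is invariant under $K'$. Finally, $a_\varpi(q^2)^{-1}\bar N(\Z_\varpi)a_\varpi(q^2)\subset K'$.
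\end{proof}

\subsection{The Majorant as a Matrix Coefficient}
Let $j_k=\lceil2\log_pq\rceil$. Let $\delta_k\in L^2(M(\Z_\varpi))$ be $\nu_k$ times the characteristic function of $M_k$, so that $\|\delta_k\|_2=\nu_k^{1/2}$.

\begin{prop}\label{thicken}
There is a linear map $\iota_k:L^2(M(\Z_\varpi))\rightarrow L^2([G])^J$ of norm $O(1)$, commuting with right translation by $M(\Z_\varpi)$, such that
\begin{equation*}
 B(j_k+i,k)=\langle U^i\Psi_k,\iota_k\delta_k\rangle\qquad\text{for all }i\geq0 .
\end{equation*}
\end{prop}
\begin{proof}
Let $y_0$ be the idele which is $q^{-2}$ at $\varpi$, $p^{j_k}$ at $p$, and $1$ elsewhere. Let $y$ be its product with the rational number $q^2p^{-j_k}$. Then $y$ is a unit at every finite place, and $p^{-1}<y_\infty\leq1$. Left invariance under $G(\Q)$ gives
\begin{equation}\label{shifted}
 B(j_k+i,k)=\int\limits_\Omega\int\limits_{[N]}\Psi_k\left(u\,a(y)\,b\,a_p^i\right)du\,db .
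\end{equation}
Let $K''=J\times\prod_{v\neq p,\varpi}K_v$. Define $\iota_k$ by
\begin{equation}\label{iota}
 \langle F,\iota_k\delta\rangle=\int F\left(u\,a(y)\,b\,\kappa\,h\,\bar u\right)\overline{\delta(h)}\ du\,db\,d\kappa\,dh\,d\bar u ,
\end{equation}
where the integral is over $[N]\times\Omega\times K''\times M(\Z_\varpi)\times\bar N(\Z_\varpi)$.

An average over $N(\Z_\varpi)$ may be inserted in front of $h$, since it is absorbed by $[N]$. The product measure on $N(\Z_\varpi)M(\Z_\varpi)\bar N(\Z_\varpi)$ is the normalized restriction of Haar measure on $K_\varpi$. This set has measure at least $1/D$, by the Bruhat decomposition modulo $\varpi$. The Cauchy--Schwarz inequality now gives
\begin{equation*}
 |\langle F,\iota_k\delta\rangle|^2\ll\|\delta\|_2^2\int\limits_{[N]}\int\limits_{\Omega\times K}|F(u\,a(y)g)|^2\,dg\,du\ll\|\delta\|_2^2\,\|F\|_2^2 ,
\end{equation*}
because $u\,a(y)$ may be taken in a fixed compact subset of $G(\A)$. Thus $\iota_k$ is well defined and has norm $O(1)$. Its image is fixed by $J$. It is equivariant because $M(\Z_\varpi)$ normalizes $\bar N(\Z_\varpi)$.

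Take $F=R(a_p^i)\Psi_k$ and $\delta=\delta_k$ in \eqref{iota}. By Lemma~\ref{invariance}, the variables $h$, $\bar u$, and $\kappa_v$ for $v\neq p$ drop out. The function $F$ is also invariant under $M(\Z_p)\bar N(p\Z_p)$, and the remaining factor $N(\Z_p)$ of $J$ is absorbed by $[N]$. So \eqref{iota} reduces to \eqref{shifted}. Since $\Psi_k$ and $\iota_k\delta_k$ are fixed by $J$, the operator $R(a_p^i)$ may be replaced by $U^i$.
\end{proof}

The index $\nu_k$ cancels from the product of the two norms:
\begin{equation}\label{balance}
 \|\Psi_k\|_2\,\|\iota_k\delta_k\|_2\ll1 .
\end{equation}
In particular, $B(j,k)\leq B(j,0)\ll1$ for all $j,k\geq0$.

\section{The Contribution of the Small Representations}\label{share}

This section contains the only use of the linear independence of $w$ in the upper bound.

\begin{prop}\label{smallpart}
For all $k\geq0$,
\begin{equation*}
 \|\mathcal P\iota_k\delta_k\|_2\ll(k+1)^{r/2}q^{-\sigma}\nu_k^{1/2}.
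\end{equation*}
\end{prop}
\begin{proof}
Let $\mu=\lfloor m/2\rfloor-r$ be the Witt index of $V_0(\Q_\varpi)$. Choose hyperbolic pairs $y_i,y_i^*$, $1\leq i\leq\mu$, in $L_0\otimes\Z_\varpi$. The vectors $y_i^*+\frac12\sum_{j\leq r}(w_i,w_j)y_j$, $1\leq i\leq r$, are independent modulo $\varpi$ and have the same Gram matrix as $w$. By Witt's theorem modulo $\varpi$ and Hensel's lemma, the pairs can therefore be chosen so that $(w_i,y_j)\equiv\delta_{ij}\pmod\varpi$ for $i,j\leq r$.

Let $X'$ be the $\Z_\varpi$-span of the $y_i$, and let $w_i'$ be the functional $(w_i,\cdot)$ on $X'$. Then $w_1',\ldots,w_r'$ are part of a basis of the dual lattice $X'^*$. Let $Z'=\exp(\wedge^2X')$, a compact abelian subgroup of $M(\Z_\varpi)$. Call a character of $Z'$ \emph{singular} if it is given by an alternating form over $\Q_\varpi$ of rank less than $2r$. In a unitary representation of $Z'$, let $E$ be the projection to the sum of the singular eigenspaces. By Proposition~\ref{rank}, $\mathcal P=\mathcal PE$. Since $\iota_k$ is equivariant,
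\begin{equation}\label{reduce}
 \|\mathcal P\iota_k\delta_k\|_2\leq\|\iota_kE\delta_k\|_2\ll\|E\delta_k\|_2 .
\end{equation}

The translates of $\delta_k$ by $Z'/(Z'\cap M_k)$ are orthogonal. Hence $\|E\delta_k\|_2^2/\nu_k$ is the proportion of singular characters among the characters of this finite group. An element $\exp(z)$ of $Z'$ lies in $M_k$ if and only if $z(w_i')\equiv0\pmod q$ for all $i$. So the characters in question are given by the forms
\begin{equation*}
 q^{-1}\sum_{i=1}^rw_i'\wedge x_i,\qquad x_1,\ldots,x_r\in X'^*,
\end{equation*}
and Haar measure on the $x_i$ gives the uniform measure on these characters.

If such a character is singular, then $\sum w_i'\wedge x_i$ is congruent modulo $q$ to an integral form of rank less than $2r$. All its Pfaffians of order $2r$ are then divisible by $q$, that is,
\begin{equation*}
 w_1'\wedge x_1\wedge\cdots\wedge w_r'\wedge x_r\equiv0\pmod q .
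\end{equation*}
Equivalently, $\bar x_1\wedge\cdots\wedge\bar x_r\equiv0\pmod q$, where $\bar x_i$ is the image of $x_i$ in $X'^*/\langle w_1',\ldots,w_r'\rangle\cong\Z_\varpi^{\mu-r}$.

Outside a set of measure zero the $\bar x_i$ are independent. The valuation of their exterior product is then $v_1+\cdots+v_r$, where $v_i$ is the valuation of $\bar x_i$ modulo the saturation of $\langle\bar x_1,\ldots,\bar x_{i-1}\rangle$. For fixed $\bar x_1,\ldots,\bar x_{i-1}$, the probability that $v_i\geq k_i$ is
\begin{equation*}
 \varpi^{-k_i(\mu-r-i+1)}\leq\varpi^{-k_i(\mu-2r+1)}=\varpi^{-2\sigma k_i}.
\end{equation*}
Sum over the nonnegative integers $k_i$ with $k_1+\cdots+k_r=k$. This shows that the proportion of singular characters is at most $(k+1)^rq^{-2\sigma}$, and the proposition follows from \eqref{reduce}.
\end{proof}

\section{Induction on Scales}\label{induction}

\subsection{Comparison of Two Scales}

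\begin{prop}\label{step}
For $k\geq0$ and $j\geq j'\geq j_k$,
\begin{equation*}
 B(j,k)\ll(j+1)^C\left[q^{-\sigma}+p^{-r^2(j-j')}\left(\max_{0\leq e<d}B(j'+e,k)+\left(q^2p^{-j'}\right)^\sigma\right)\right].
\end{equation*}
\end{prop}
\begin{proof}
For $i\geq0$ define
\begin{equation*}
 x_i=\langle U^i(1-\mathcal P)\Psi_k,\iota_k\delta_k\rangle .
\end{equation*}
The projection $\mathcal P$ commutes with $U$, and $\|U\|\leq1$. By Lemma~\ref{invariance} and Propositions~\ref{thicken} and~\ref{smallpart},
\begin{equation}\label{close}
 B(j_k+i,k)=x_i+O\left((k+1)^{r/2}q^{-\sigma}\right).
\end{equation}
The vector $(1-\mathcal P)\Psi_k$ is fixed by $K_p$, so its spectral decomposition involves only unramified representations which are not small. Proposition~\ref{polynomial} and \eqref{balance} give
\begin{equation}\label{recurrence}
 \sum_{e=0}^dQ_e\,x_{i+e}\ll(i+1)^Dp^{-\sigma i},
\end{equation}
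where $Q(z)=\sum Q_ez^e$.

Regard \eqref{recurrence} as an inhomogeneous linear recurrence. The companion matrix of $Q$ has spectral radius $p^{-r^2}$, so its $i$th power has norm $O((i+1)^dp^{-r^2i})$. Solving forward from $i'\leq i$, and using $\sigma\geq r^2$, gives
\begin{equation*}
 x_i\ll(i+1)^{d+D+1}p^{-r^2(i-i')}\left(\max_{0\leq e<d}|x_{i'+e}|+p^{-\sigma i'}\right).
\end{equation*}
Take $i=j-j_k$ and $i'=j'-j_k$, and apply \eqref{close} on both sides. The result follows because $p^{j_k}\ll q^2$ and $k\ll j$.
\end{proof}

\subsection{The Iteration}
Let $\theta=r^2/\sigma$. By \eqref{sigma}, $\theta<1/3$. Let $k(j)$ be the largest integer $k$ with $\varpi^k\leq p^{\theta j}$.

\begin{prop}\label{iterate}
For all $j\geq0$,
\begin{equation*}
 B(j,k(j))\leq\varpi^\sigma p^{-r^2j}\exp\left(C\log^2(j+2)\right).
\end{equation*}
\end{prop}
\begin{proof}
Put $A(j)=p^{r^2j}B(j,k(j))$, and fix $\lambda$ with $3\theta<\lambda<1$. Let $j'=\lceil3\theta j\rceil$. There is a constant $j_1$ such that $j'+d\leq\lambda j$ whenever $j\geq j_1$.

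Suppose $j\geq j_1$, and let $k=k(j)$. Then $\varpi^{-1}p^{\theta j}<q\leq p^{\theta j}$. Therefore, $j'\geq j_k$, and
\begin{equation*}
 q^{-\sigma}\leq\varpi^\sigma p^{-r^2j},\qquad\left(q^2p^{-j'}\right)^\sigma\leq p^{-\theta\sigma j}=p^{-r^2j}.
\end{equation*}
For $0\leq e<d$ one has $k(j'+e)\leq k$. By Lemma~\ref{monotone},
\begin{equation*}
 B(j'+e,k)\leq B(j'+e,k(j'+e))\leq p^{-r^2j'}A(j'+e).
\end{equation*}
Substituting these bounds in Proposition~\ref{step} gives
\begin{equation*}
 A(j)\ll(j+1)^C\Big(\varpi^\sigma+\max_{i\leq\lambda j}A(i)\Big).
\end{equation*}
For $j<j_1$ one has $A(j)\ll1$. This range is reached after $O(\log(j+2))$ applications of the last inequality, which proves the proposition.
\end{proof}

\subsection{Proof of Theorem~\ref{thm2}}
By density, assume that $f$ is continuous, and normalize it by $\|f\|_2=1$. The function $f_w$ vanishes on $G(\R)$ unless $w$ lies in a lattice which depends only on $K$ and is integral outside $S$. Assume that it does. In a basis of $L_0$, some $r\times r$ minor of $w$ is nonzero, and its numerator is $O(\|w\|^r)$. For large $x$ the product of the good primes up to $x$ exceeds $e^{cx}$, with $c>0$. Hence there is a good prime $\varpi\neq p$ with
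\begin{equation*}
 \varpi\ll\log(2+\|w\|)
\end{equation*}
such that the components of $w$ are independent modulo $\varpi$.

Choose a multiple $j$ of $j_0$ with $p^j\leq T<p^{j+j_0}$. After a fixed enlargement of $\Omega$, it suffices to treat $T=p^j$. The index $p^{-j}w$ satisfies the assumptions of Section~\ref{global}. Form the integrals $B$ with this index. By \eqref{switch}, Lemma~\ref{monotone}, and Proposition~\ref{iterate},
\begin{equation*}
 \int\limits_\Omega\left|f_w\left(a_\infty(p^{-j})b\right)\right|db\leq B(j,k(j))\ll\varpi^\sigma p^{-(r^2-\epsilon)j}.
\end{equation*}
This proves Theorem~\ref{thm2}. \qed

\section{Theta Lifts}\label{theta}

Suppose that $m$ is even. Let $W$ be a symplectic space of dimension $2r$, let $H=\Sp(W)$, and let $\omega$ be the Weil representation of $G(\A)\times H(\A)$. I use the mixed model, on the Schwartz--Bruhat functions on $W^r(\A)\times V_0^r(\A)$; see~\cite{R}.

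Let $x_0\in W^r$ be a basis of a Lagrangian subspace. Its stabilizer $N_H$ is the unipotent radical of a Siegel parabolic subgroup. Denote the Levi elements by $h(A)$, $A\in\GL_r$. With a suitable choice of signs,
\begin{align*}
 \omega(a(t),1)\Phi(x,v)&=|t|^{r^2}\Phi(tx,v),\\
 \omega(u,1)\Phi(x_0,v)&=\psi_v(u)\,\Phi(x_0,v),\qquad u\in N(\A),\\
 \omega(1,h(A))\Phi(x_0,v)&=\chi_V(\det A)\,|\det A|^{m/2-r}\,\Phi(x_0A^{-1},vA),
\end{align*}
where $\chi_V$ is the quadratic character of $V$. The theta lift of a cusp form $\varphi$ on $H$ is
\begin{equation*}
 \Theta(g)=\int\limits_{[H]}\ \sum_{x\in W^r(\Q),\ v\in V_0^r(\Q)}\omega(g,h)\Phi(x,v)\,\overline{\varphi(h)}\,dh .
\end{equation*}

\begin{prop}\label{lower}
Let $w$ be linearly independent, and suppose that $\Theta_w(1)\neq0$. Then for every sufficiently large prime $p$ and every $j\geq0$,
\begin{equation*}
 \left|\Theta_w\left(a_p^j\right)\right|\geq\tfrac12\,p^{-r^2j}\,|\Theta_w(1)| .
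\end{equation*}
\end{prop}
\begin{proof}
The unfolding is the standard one. Integration over $[Z_X]$ leaves only the $x$ which span an isotropic subspace. A linear relation among the components of such an $x$ forces the same relation among the components of every index to which it contributes. So only the bases of Lagrangian subspaces contribute to $\Theta_w$. These form one orbit under $H(\Q)$, and at $x=x_0$ only the term $v=w$ survives. Thus
\begin{equation}\label{unfold}
 \Theta_w(g)=\int\limits_{N_H(\A)\backslash H(\A)}\omega(g,h)\Phi(x_0,w)\,\overline{\varphi_w(h)}\,dh ,
\end{equation}
where $\varphi_w$ is the Fourier coefficient of $\varphi$ along $N_H$ attached to the Gram matrix of $w$. It is a bounded function.

Consider the local integrals of $|\omega(1,h)\Phi(x_0,w)|$ in Iwasawa coordinates. Each of them converges, since the integrand decreases rapidly in both $A$ and $A^{-1}$. Almost all of them equal one.

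Take $p$ so large that all the data are unramified at $p$ and $w$ is independent modulo $p$. Then $wA$ is integral if and only if $A$ is integral. The Iwasawa decomposition at $p$ turns \eqref{unfold} into
\begin{equation*}
 \Theta_w\left(a_p^j\right)=p^{-r^2j}\sum_A\chi_V(\det A)\,|\det A|_p^{m/2-2r-1}\,I(A).
\end{equation*}
The sum is over the $A\in\GL_r(\Q_p)/\GL_r(\Z_p)$ such that $A$ and $p^jA^{-1}$ are integral. The number $I(A)$ is the integral over the other places, with $\varphi$ translated by $h(A)$. By the previous paragraph $I(A)$ is bounded independently of $A$ and $p$. The case $j=0$ shows that $I(1)=\Theta_w(1)$.

There are at most $p^{re}$ integral cosets with $|\det A|_p=p^{-e}$, and $m/2-3r-1\geq1$. So the terms with $A\neq1$ contribute $O(1/p)$ to the sum, uniformly in $j$.
\end{proof}

The existence of quaternionic forms among these lifts is known.

\begin{theorem}[\cite{P2}; see also \cite{L2,L3,W1}]\label{exist}
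Suppose that $V$ has signature $(4,n)$, with $n\geq56$ even, and that $\ell$ is even and sufficiently large. For suitable Schwartz data, the theta lifts of holomorphic Siegel cusp forms of degree two and weight $\ell+2-n/2$ are cuspidal quaternionic modular forms of weight $\ell$. The Siegel form and the data may be chosen so that the lift has a nonzero Fourier coefficient.
\end{theorem}

This is Pollack's quaternionic Saito--Kurokawa lift. In terms of representations, the archimedean lift is a quaternionic discrete series by~\cite{L2}, the global lift is nonzero and square-integrable by~\cite{L3}, and it is then cuspidal by~\cite{W1}.

\section{Proof of Theorem 1}

The upper and lower bounds can now be put together.

\begin{restatement}
Suppose that $V$ has signature $(4,n)$ with $n\geq56$. Let $\phi$ be a cuspidal quaternionic modular form on $G$ of weight $\ell$ and arbitrary level. Then for every $\epsilon>0$
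\begin{equation*}
 c_\phi(w)\ll_{\phi,\epsilon}\|w\|^{2\ell-2+\epsilon}.
\end{equation*}
If $n$ is even, and $\ell$ is even and sufficiently large, then there is such a form with $|c_\phi(w)|\gg\|w\|^{2\ell-2}$ for infinitely many $w$.
\end{restatement}
\begin{proof}
An indefinite rational quadratic form in at least five variables is isotropic, so $V$ has Witt index four. Also $m=n+4\geq60$. Thus Theorem~\ref{thm2} applies with $r=2$.

Let $f$ be the coordinate of $\phi$ in Theorem~\ref{whittaker}. It is a cusp form, so it is square-integrable. By a theorem of Harish-Chandra \cite[Theorem 1]{HC}, $f=R(\alpha)f$ for some $\alpha\in C_c^\infty(G(\R))$. Let $\Omega$ be the support of $\alpha$. Then $f_w(g)\ll\int_\Omega|f_w(gb)|\,db$ for all $g$ and $w$.

Suppose that $c_\phi(w)\neq0$. Then $w$ is linearly independent and lies in a fixed lattice. Discarding finitely many indices, assume that $T=\|w\|\geq1$. Since $\beta$ is linear, $T^{-1}|\beta(w)|$ is bounded above, and so $K_0(T^{-1}|\beta(w)|)$ is bounded below. Theorems~\ref{whittaker} and~\ref{thm2} give
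\begin{equation*}
 |c_\phi(w)|\,T^{-2\ell-2}\ll\left|f_w\left(a_\infty(T^{-1})\right)\right|\ll T^{-4+\epsilon}.
\end{equation*}
This is the upper bound.

For the last assertion, let $\phi$ be a lift from Theorem~\ref{exist}, and fix $w$ with $c_\phi(w)\neq0$. Its coordinate $f$ is a theta lift with $f_w(1)\neq0$. Choose a good prime $p$ for which Proposition~\ref{lower} holds. If $j_0\mid j$, then Theorem~\ref{whittaker} and \eqref{switch} give
\begin{equation*}
 \frac{c_\phi(p^jw)}{c_\phi(w)}=p^{(2\ell+2)j}\,\frac{f_{p^jw}\left(a_\infty(p^{-j})\right)}{f_w(1)}=p^{(2\ell+2)j}\,\frac{f_w\left(a_p^j\right)}{f_w(1)} .
\end{equation*}
Hence $|c_\phi(p^jw)|\geq\frac12\,p^{(2\ell-2)j}\,|c_\phi(w)|$ for all such $j$.
\end{proof}

\end{document}
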